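# An Optimal Semi-Streaming Algorithm for Submodular $p$-Set Packing under Random Arrival Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider maximizing a non-negative submodular function subject to a $p$-set packing (hypergraph matching) constraint when the elements arrive in a uniformly random order. For every $\varepsilon>0$ and every large enough constant $p$, we give a polynomial time single-pass semi-streaming algorithm with approximation ratio $(1/4+\varepsilon)p$. The best previous ratio in this model was $p+o(p)$. Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, the constant $1/4$ is optimal even for offline algorithms and the cardinality objective. For submodular objectives, monotone or not, our ratio also improves over the previous offline algorithms. The proof combines an offline procedure, which outputs either a good solution or a dual certificate that extends to unseen elements, with a method for locating optimal elements whenever such certificates overfit a sample of the stream.

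## 1 Introduction

Many selection problems ask to maximize a submodular function $f\colon 2^{\mathcal N}\to\mathbb R_{\ge0}$ when every element takes part in at most $p$ constraints. The basic constraint of this kind is *$p$-set packing*. Each element $e\in\mathcal N$ comes with a set $V(e)$ of at most $p$ vertices, and a set of elements is feasible, or a *packing*, if their vertex sets are pairwise disjoint. Set packing includes $p$-dimensional matching. It is a special case of $p$-matchoids, matroid $p$-parity and $p$-exchange systems, and it is the source of the known NP-hardness of approximation for these classes. The achievable ratios grow linearly with $p$, so the main question is the value of the leading constant.

In the *data stream* model, the $n$ elements of $\mathcal N$ arrive one at a time. A *semi-streaming* algorithm may use $O(r\cdot\mathrm{polylog}(n))$ memory, where $r$ is the maximum size of a packing and $p$ is regarded as a constant. Buchbinder, Feldman, Liu and Sarkar [BFLS26] showed that, under a uniformly random arrival order, an offline algorithm can be converted into a single-pass semi-streaming algorithm at the cost of adding roughly $p$ to its ratio. The direct algorithms of Shadravan [Sha20] and Aggarwal [Agg26] achieve $p+o(p)$, essentially the ratio of greedy. Offline algorithms do considerably better. In particular, Hajiaghayi and Mittal [HM26] recently proved that the optimal offline constant for linear objectives is $1/4$. This leaves open whether a single random order pass forces any loss in the leading constant.

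### 1.1 Our Results

We show that it forces no loss, even for non-monotone submodular objectives.

**Theorem 1.1.** *For every $\varepsilon>0$ there is $p_0$ such that the following holds for every constant $p\ge p_0$. There is a polynomial time single-pass algorithm for maximizing a non-negative submodular function subject to a $p$-set packing constraint that uses $O(r\cdot\mathrm{polylog}(n))$ memory and, under a uniformly random arrival order, achieves $(1/4+\varepsilon)p$-approximation in expectation.*

| Objective | Offline (previous) | Random order, [BFLS26] | Random order, best previous | Random order, this work |
|---|---|---|---|---|
| Linear | $1/4$ [HM26] | $3/2$ | $1$ [Sha20, Agg26] | **1/4** |
| Monotone submodular | $1/2$ [War12, ST26] | $3/2$ | $1$ [Sha20] | **1/4** |
| Non-monotone submodular | $0.819$ [FW26] | $1.819$ | $1$ [Agg26] | **1/4** |

*Table 1: The constant $c$ in ratios of the form $cp+o(p)$ for $p$-set packing, in time polynomial for fixed $p$.*

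**Optimality.** For large $p$, approximating unweighted $p$-dimensional matching within $p/(4+\varepsilon)$ is NP-hard under randomized reductions [HM26, Theorem 1.3]. Hence, unless $\mathsf{NP}\subseteq\mathsf{BPP}$, Theorem 1.1 determines the leading constant in all three rows of Table 1, both for random order streams and offline.

**Scope.** The result is asymptotic in $p$, and the hidden constants are very large. The algorithm reads the sets $V(e)$. Some such access is to be expected, since Aggarwal [Agg26] showed that, for intersections of $p$ partition matroids, beating $p$ with only a feasibility oracle requires linear memory. We do not know whether Theorem 1.1 extends to general $p$-matchoids.

### Techniques

The algorithm guesses a value $\tau$ slightly below the optimum. We write $\theta=\tau/p$, and call a packing *good* if its value is at least $(4-20\varepsilon)\theta$. An *item* $i=(e_i,w_i)$ is an element together with a guess for its marginal value, and we write $s_i=\sqrt{w_i}$. The optimal solution induces a set $\bar O$ of *optimal items*, whose total weight $W$ is slightly above $\tau$. Section 2 gives the exact definitions, and the assumptions under which the two propositions below are stated.

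A *price vector* is a non-negative vector $a$ on the vertices with $\|a\|_2^2\le(1+3\varepsilon)\theta$. We write $a(e)=\sum_{v\in V(e)}a_v$. A *certificate* consists of a price vector $a$ and a set $B$ of *banned* items. It *covers* item $i$ if $i\in B$ or $a(e_i)\ge(1-5\varepsilon)s_i$. Prices alone can never cover all of $\bar O$.

**Proposition 1.2.** *Let $\zeta>0$, and let $p$ be large enough in terms of $\varepsilon$ and $\zeta$. There is a deterministic polynomial time algorithm that, given a set $K$ of items, outputs either a good packing or a certificate $(a,B)$ that covers $K$ and satisfies $w(\bar O\cap B)\le\zeta W$. The algorithm uses $O(|K|+r\log n)$ words. The certificate is specified by $O(r\log n)$ integers of $O(\log n)$ bits, and it can be evaluated in polynomial time on any item, whether or not the item is in $K$.*

The proof, in Section 4, builds on [HM26]. The quadratic potential, the descent towards a cheap small packing, the use of the AM–GM inequality to obtain $1/4$ and the round-or-cut structure all come from that work. Their rounding relies on local distributions over packings of an instance that is known in full. We replace these by cuts that remain valid for elements never seen, and that also account for a submodular objective. The cuts come from a search tree in the style of representative families [Mon85, HW23].

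Proposition 1.2 suggests a natural plan, similar to the growing pool of [BENW16]: compute a certificate, store the uncovered elements in the next part of the stream, and repeat. The difficulty is that only a small sample of $\bar O$ is stored in each round. The next prices may cover exactly this sample, in which case no progress is made.

Our main new idea is that such overfitting can be exploited. We compute many certificates from random halves of the sample, and look for elements whose price is correlated with their inclusion, as in tracing attacks on private data [DSSUV15]. In a round without progress, this yields a set of items in which $\bar O$ has *constant density*. Such instances turn out to be easy.

**Proposition 1.3.** *Let $\Lambda\ge1$, and let $p$ be large enough in terms of $\varepsilon$ and $\Lambda$. There is a randomized algorithm, running in polynomial time and linear space, that given a set $E$ of items with $w(E)\le\Lambda\tau$ and $w(\bar O\cap E)\ge\tau/\Lambda$ outputs a good packing with probability at least $1-\varepsilon$.*

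We prove Proposition 1.3 in Section 5. Section 3 derives Theorem 1.1 from the two propositions.

## 2 Preliminaries

We fix $\varepsilon\le1/100$ and prove a ratio of $(1/4+O(\varepsilon))p$ with an absolute hidden constant. Elsewhere, $O(\cdot)$ may hide dependence on $p$ and $\varepsilon$. We denote an optimal packing by $O$, set $OPT=f(O)$, and write $f(T\mid S)=f(S\cup T)-f(S)$.

### Oracles and Windows

The algorithm knows $n$ and $r\le n$. It has a value oracle for arbitrary sets of stored elements, and performs arithmetic at unit cost. Elements and vertices have names of $O(\log n)$ bits. We assume that each $V(e)$ is non-empty, adding a private vertex if necessary.

We view the random order as generated by independent uniform arrival times in $[0,1]$. A *window* is the set of elements arriving in a fixed time interval. The algorithm can split the stream into windows by drawing their sizes from the appropriate multinomial distribution (see [BFLS26, Section 5.2]).

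### Submodular Functions

**Lemma 2.1** (Double greedy [BFNS15])**.** *Given a set $S$, one can deterministically find, in linear time and space, a subset of $S$ of value at least $\frac13\max_{T\subseteq S}f(T)$.*

**Lemma 2.2.** *If $T_1\setminus A,\dots,T_k\setminus A$ are pairwise disjoint, then $\sum_j\big(f(A)-f(A\cup T_j)\big)\le f(A)$.*

*Proof.* By submodularity and non-negativity, $\sum_jf(T_j\mid A)\ge f(\bigcup_jT_j\mid A)\ge-f(A)$. ∎

### Items

Our guarantees on solution quality are proved under the following two assumptions, which are removed at the end of Section 3. The time and space bounds do not depend on them.

- **(A1)** The empty set and all singletons have value less than $4\,OPT/p$.
- **(A2)** $(1-36\varepsilon)OPT\le\tau\le(1-35\varepsilon)OPT$.

The *allowed weights* are the numbers $\tau(1+\varepsilon)^{-k}$, for integer $k$, that lie in $[\varepsilon\tau/r,\tau]$. An item is a pair of an element and an allowed weight. We write $V(i)=V(e_i)$, and say that two items *meet* if their vertex sets intersect. When a set of items appears inside $f$, we mean the set of their elements.

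Order $O$ arbitrarily, and let $d_o=f(o\mid O_{<o})$. By submodularity and optimality, $d_o\ge f(o\mid O-o)\ge0$. By (A1), $d_o<4\,OPT/p\le8\theta$.

Let $w_o$ be the largest allowed weight that is at most $(1-\varepsilon)d_o$. The set $\bar O$ consists of the items $(o,w_o)$ for which this weight exists, and we identify such an item with $o$. Every $T\subseteq\bar O$ satisfies $f(T)\ge w(T)$. For large $p$,
$$OPT\ge W=w(\bar O)\ge(1-2\varepsilon)(OPT-f(\varnothing))-\varepsilon\tau\ge(1-4\varepsilon)OPT .$$
Hence $W/2\le\tau\le(1-30\varepsilon)W$. Since $O$ is a packing, the Cauchy–Schwarz inequality gives, for every price vector $a$,
$$\sum_{o\in\bar O}a(o)^2\le p\|a\|^2\le(1-13\varepsilon)^2W\qquad\text{and}\qquad\sum_{o\in\bar O}s_o\,a(o)\le(1-13\varepsilon)W. \tag{1}$$

We say that a set $T\subseteq\mathcal N$ *damages* $o\in\bar O$ if $f(o\mid T')<w_o$ for some $T'\subseteq T$.

**Lemma 2.3.** *The optimal items damaged by $T$ have total weight at most $\big(f(T)+f(O)-f(O\cup T)\big)/\varepsilon$.*

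*Proof.* The terms $d_o-f(o\mid O_{<o}\cup T)$, for $o\in O$, are non-negative and add up to $f(O)-f(\varnothing)-f(O\cup T)+f(T)$. If $o$ is damaged, then $f(o\mid O_{<o}\cup T)<w_o\le(1-\varepsilon)d_o$, so its term is at least $\varepsilon w_o$. ∎

## 3 The Single-Pass Algorithm

This section proves Theorem 1.1 given Propositions 1.2 and 1.3. We use the parameters
$$\rho=\lceil1/\varepsilon\rceil,\qquad\delta=\frac{\varepsilon}{2\rho+1},\qquad c=\frac{\varepsilon\delta}{4},\qquad\zeta=\frac{\varepsilon c}{2},\qquad k=\lceil384c^{-4}\ln n\rceil .$$
None of them depends on $p$.

### 3.1 Covering the Rest of the Stream

We first use iterated sampling, in the spirit of Clarkson [Cla95], to cover almost all the elements that have not yet arrived.

**Lemma 3.1.** *There is a polynomial time semi-streaming procedure that gets a set $K_0$ of $r\cdot\mathrm{polylog}(n)$ stored elements and reads the next window of length $\delta$. It outputs either a good packing, or a price vector $a$ together with membership tests for a set $B$ of items and a set $D$ of elements, such that:*

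1. *$w(\bar O\cap B)\le cW/2$.*
2. *$D\cap K_0=\varnothing$, and every item $i\notin B$ with $e_i\notin D$ satisfies $a(e_i)\ge(1-7\varepsilon)s_i$.*
3. *With probability at least $1-n^{-2}$, only $O(r\log^5n)$ elements of $D$ arrive after the window.*

*Proof.* Split the window into $L=\lceil(1+\log_2n)/\varepsilon\rceil$ equal sub-windows. We compute one certificate after each of them. An element *violates* a certificate if one of its items is not covered. The *level* of an element is the number of certificates computed so far that it violates.

In each sub-window, we store the first $\kappa=\Theta(Lr\log^2n)$ elements of every level. We then apply Proposition 1.2 to all the items of these elements and of $K_0$.

Suppose that no good packing is found. Let $a$ be the average of the $L$ price vectors. Let $B$ contain the items banned at least $\varepsilon L$ times, and let $D$ contain the elements whose final level is at least $\varepsilon L$. Then $w(\bar O\cap B)\le\zeta W/\varepsilon$, which is Property 1. Elements of $K_0$ violate no certificate. An item $i\notin B$ with $e_i\notin D$ is covered by the prices of at least $(1-2\varepsilon)L$ certificates. These two facts give Property 2.

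For Property 3, fix a sub-window and a level $h$, and condition on the past. Let $n_h$ be the number of level $h$ elements yet to arrive. Consider a fixed potential certificate that is violated by more than $n_h/(2L)+\kappa L/\delta$ of them. It can be output only if none of these violators is stored. In that case, either no violator falls in the sub-window, or the first $\kappa$ remaining elements of level $h$ are all non-violators. This has probability at most $e^{-\kappa}+e^{-\kappa/(2L)}$. There are $\exp(O(r\log^2n))$ potential certificates. Thus, with probability at least $1-n^{-2}$, no such certificate is output for any sub-window and level.

Let $N_h$ be the number of elements that reach level $h$ before they arrive. We always have $n_h\le N_h$, so summing over the sub-windows gives $N_{h+1}\le N_h/2+\kappa L^2/\delta$. Therefore $N_h\le n2^{-h}+2\kappa L^2/\delta$. Taking $h=\lceil\varepsilon L\rceil$ completes the proof. ∎

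### 3.2 The Algorithm and Its Analysis

We split the time interval $[0,\varepsilon]$ into consecutive windows $R_0,R_1,R_1',\dots,R_\rho,R_\rho'$ of length $\delta$. The window $R_0$ is reserved for guessing $\tau$.

> **Algorithm 1** (for a given $\tau$)
>
> Let $A_1=\varnothing$. For $t=1,\dots,\rho$:
>
> 1. Store the elements of $A_t\cap R_t$. For each such element $e$, draw independent uniform signs $\chi_{1,e},\dots,\chi_{k,e}\in\{\pm1\}$.
> 2. Run $k$ copies of Lemma 3.1 in parallel on $R_t'$. Copy $j$ gets $K_0=\{e\in A_t\cap R_t:\chi_{j,e}=1\}$ and outputs $(a_j,B_j,D_j)$. Let $A_{t+1}=A_t\cup\bigcup_jD_j$.
> 3. Let $\boldsymbol\chi_e=(\chi_{j,e})_{j}/\sqrt k$ and $\mathbf a_v=(a_{j,v})_j/\sqrt k$. A vertex $v\in V(e)$ *recognizes* $e\in A_t\cap R_t$ if $\langle\boldsymbol\chi_e,\mathbf a_v\rangle>\frac c2\|\mathbf a_v\|$. Let $y_e$ be the sum of $\|\mathbf a_v\|$ over the vertices that recognize $e$.
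> 4. Apply Proposition 1.3, with $\Lambda=512/(\varepsilon c^4)$, to $E_t=\{i: e_i\in A_t\cap R_t,\ s_i\le4y_{e_i}/c\}$.
>
> Return the best packing found.

The sets $A_t$ are kept as membership tests. If a copy outputs a good packing, we set $a_j=0$ and $B_j=D_j=\varnothing$.

By Property 3, with probability $1-O(\log n)/n^2$, Step 1 stores only $O(r\log^6n)$ elements in each round. We abort if this bound is exceeded. Below we analyze the algorithm without the abort, and add the probability of aborting to the failure probability at the end.

For a set $A$ of elements, let $\bar w(A)$ be the weight of the optimal items whose elements lie in $A$. Call round $t$ *stalled* if $\bar w(A_{t+1}\setminus A_t)\le\varepsilon W$. Since $\rho\ge1/\varepsilon$, some round is stalled. The next lemma shows that the prices of such a round overfit.

**Lemma 3.2.** *For large enough $p$, the following holds with probability at least $1-\varepsilon$. Either Step 2 finds a good packing, or every stalled round $t$ satisfies*
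$$\sum_{o\in\bar O\cap A_t\cap R_t}s_o\sum_{v\in V(o)}\langle\boldsymbol\chi_o,\mathbf a_v\rangle\ge cW. \tag{2}$$

*Proof.* We first describe the required random events. For the analysis, give signs to all elements in every round. Fix a round $t$, let $t_0$ be the time at which $R_t$ starts, and condition on everything before $t_0$. Let $Y$ be the set of optimal items in $A_t$ that have not yet arrived. For a copy $j$, let $R^\pm=\{e\in R_t:\chi_{j,e}=\pm1\}$, and define
$$I_j=w(Y\cap R^+),\qquad Z_j=\sum_{o\in Y\cap R^-}s_o\,a_j(o),\qquad\Sigma_j=\sum_{o\in Y}s_o\,a_j(o).$$

Each item of $Y$ lies in $R^+$ independently with probability $\pi=\delta/(2(1-t_0))$. Thus $I_j$ has mean $\pi w(Y)$ and variance at most $8\theta W$.

Now condition also on $R^+$, on $R_t'$ and on the arrival times within these two sets. This determines $a_j$, because copy $j$ does not use $R^-$. Each remaining element lies in $R^-$ independently with probability $\pi'=\delta/(2(1-t_0-3\delta/2))\le\pi/(1-\varepsilon)$. By (1), the conditional mean of $Z_j$ is at most $\pi'\Sigma_j\le\pi(\Sigma_j+\varepsilon W)$, and its conditional variance is at most $\sum_ow_o\,a_j(o)^2\le8\theta W$.

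Let $\mathrm{err}_j$ be the sum of the absolute deviations of $I_j$ and $Z_j$ from their respective conditional means. Then $\mathbb E[\mathrm{err}_j]\le2\sqrt{8\theta W}\le6W/\sqrt p$. For large $p$, both of the following hold with probability at least $1-\varepsilon$.

- In every round, $\frac1k\sum_j\mathrm{err}_j\le cW/2$. This follows from Markov's inequality.
- The optimal items arriving in $[0,\varepsilon]$ weigh at most $2\varepsilon W$. This follows from Chebyshev's inequality, applied to the sum of $d_o$ over the elements of $O$ in this interval.

Assume these events and that Step 2 finds no good packing, and let $t$ be stalled. By Properties 1 and 2,
$$\sum_{o\in\bar O\setminus A_t}s_o\,a_j(o)\ge(1-7\varepsilon)(W-\bar w(A_t))-\varepsilon W-cW/2 .$$
Subtract this from (1), and use $c/2\le\varepsilon$ and $\bar w(A_t)\le w(Y)+2\varepsilon W$. We get
$$\Sigma_j\le(1-7\varepsilon)\bar w(A_t)-4\varepsilon W\le(1-7\varepsilon)w(Y)-2\varepsilon W .$$
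On the other hand, the elements of $Y\cap R^+$ belong to the set $K_0$ of copy $j$. Hence
$$\sum_{o\in Y\cap R_t}\chi_{j,o}\,s_o\,a_j(o)\ge(1-7\varepsilon)I_j-\frac{cW}2-Z_j\ge\pi\varepsilon W-\frac{cW}2-\mathrm{err}_j .$$
Since $\pi\varepsilon\ge2c$, averaging over $j$ gives (2). ∎

By Hoeffding's inequality, with probability at least $1-\rho/n$, every two distinct elements stored in the same round satisfy $\langle\boldsymbol\chi_e,\boldsymbol\chi_{e'}\rangle\le c^2/8$.

**Lemma 3.3.** *If this event occurs and round $t$ satisfies (2), then $w(E_t)\le\Lambda\tau$ and $w(\bar O\cap E_t)\ge\tau/\Lambda$.*

*Proof.* Suppose that a vertex recognizes $h$ elements. The sum of their unit vectors $\boldsymbol\chi_e$ has norm at least $hc/2$ and squared norm at most $h+h^2c^2/8$. Hence $h\le8/c^2$. Since $\sum_v\|\mathbf a_v\|^2\le W/p$, the Cauchy–Schwarz inequality gives $\sum_ey_e^2\le8W/c^2$. The allowed weights form a geometric sequence, so
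$$w(E_t)\le\frac2\varepsilon\sum_e\frac{16y_e^2}{c^2}\le\frac{256W}{\varepsilon c^4}\le\Lambda\tau .$$

In the rest of the proof, sums range over $o\in\bar O\cap A_t\cap R_t$. As in (1), we have $\sum_os_o\sum_{v\in V(o)}\|\mathbf a_v\|\le W$ and $\sum_oy_o^2\le W$. Therefore, pairs $(o,v)$ in which $v$ does not recognize $o$ contribute at most $cW/2$ to (2), which implies $\sum_os_oy_o\ge cW/2$.

Items outside $E_t$ have $y_o<cs_o/4$, so they contribute at most $cW/4$ to the last sum. Hence
$$cW/4\le\sum_{o\in E_t}s_oy_o\le\sqrt{w(\bar O\cap E_t)\cdot W},$$
and so $w(\bar O\cap E_t)\ge c^2W/16\ge\tau/\Lambda$. ∎

*Proof of Theorem 1.1.* Throughout the stream we keep the best among the empty set and the singletons. If (A1) fails, this is already a $p/4$-approximation. So assume (A1).

The elements of $O$ with $d_o\ge OPT/(4r)$ have $d_o$ values adding up to at least $OPT/2$, so there are at least $p/8$ of them. In particular, $n\ge p/8$. Let $M_0$ be the largest value of a singleton in $R_0$. With probability at least $1-(1-\delta)^{p/8}$, we have $OPT/(4r)\le M_0<4\,OPT/p$.

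We run Algorithm 1 in parallel for the $O(\log r)$ values $\tau=M_0(1+\varepsilon)^j$ in $[M_0,4rM_0]$. One of them satisfies (A2). For this value, Lemmas 3.2 and 3.3 and Proposition 1.3 show that a good packing is found with probability at least $1-3\varepsilon$ when $p$ is large. Its value is at least $(4-20\varepsilon)(1-36\varepsilon)OPT/p$. The time and memory bounds follow from those of the subroutines. ∎

## 4 Finding a Good Packing or a Certificate

This section proves Proposition 1.2. Let $\gamma=\varepsilon^3/2$, $\lambda=\lceil64/\varepsilon\rceil$, $b=\lambda^{\lceil2/\varepsilon\rceil}$ and $m=\lceil32/(\varepsilon\gamma\zeta)\rceil$. Sections 4.1–4.3 prove the following lemma, and Section 4.4 derives the proposition from it.

**Lemma 4.1.** *There is a deterministic polynomial time algorithm that gets a distribution $\mu$ on $K$ with $\min_i\mu_i\ge1/\mathrm{poly}(n)$ and a set $X$ of at most $mr$ elements, and outputs one of the following.*

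- *(a) A good packing.*
- *(b) A price vector $a$ with $\sum_i\mu_i\min\{1,a(e_i)/s_i\}\ge1-3\varepsilon$.*
- *(c) A packing $S\subseteq\mathcal N\setminus X$, all of whose subsets have value less than $12\theta$, and a set $C$ of items, called a cut. The cut is specified by $O(r)$ integers, has $\mu(C)\ge\gamma$, and satisfies*
$$w(\bar O\cap C)\le f(O\cap X)+\frac{f(O)-f(O\cup S)+12b\theta+2\,OPT/m}{\varepsilon}. \tag{3}$$

### 4.1 The Potential

Let $x_i=\mu_i\theta/(\varepsilon^2w_i)$. We maintain a set of *live* items, initially $K$, and a vector $u\ge0$ on them. Define
$$a_v=\sum_{i:\,v\in V(i)}u_i,\qquad\Phi(u)=2\sum_is_iu_i-\|a\|^2-\sum_i\frac{u_i^2}{x_i},\qquad g_i=\frac12\frac{\partial\Phi}{\partial u_i}=s_i-a(e_i)-\frac{u_i}{x_i}.$$
The vector $u$ is *stable* if $g_i\le\varepsilon s_i$ for every live item, and $g_i\ge-\varepsilon s_i$ whenever $u_i>0$.

We keep $u_i$ an integer multiple of $\xi_i=\varepsilon s_i/(p+1/x_i)$. If item $i$ violates stability, then changing $u_i$ by $\xi_i$ in the direction of $g_i$ increases $\Phi$ by at least $\varepsilon s_i\xi_i\ge\theta/\mathrm{poly}(n)$. Moreover, $\Phi\le\sum_ix_iw_i\le\theta/\varepsilon^2$, and $\Phi$ remains non-negative when items are deleted from a stable vector. Thus, we can always *stabilize* $u$ in polynomial time without decreasing $\Phi$.

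For stable $u$, every item in its support satisfies
$$a(e_i)\le(1+\varepsilon)s_i\qquad\text{and}\qquad u_i\le(1+\varepsilon)x_is_i. \tag{4}$$
Consider deleting a set $U$ of items from a stable vector, and let $\mathrm{out}_i=\sum_{j\notin U}u_j\,|V(i)\cap V(j)|$. Expanding the quadratic form shows that $\Phi$ decreases by exactly
$$\sum_{i\in U}u_i(g_i+s_i-\mathrm{out}_i)\le\sum_{i\in U}u_i\big((1+\varepsilon)s_i-\mathrm{out}_i\big). \tag{5}$$
By (4), the term of item $i$ is at most $(1+\varepsilon)^2x_iw_i\le2\mu_i\theta/\varepsilon^2$.

We start by stabilizing $u=0$.

**Observation 4.2.** *If the resulting vector has $\Phi(u)\le\theta$, then $a$ is a valid output of type (b).*

*Proof.* We have $\Phi(u)=\sum_iu_i(s_i+g_i)\ge(1-\varepsilon)\sum_iu_is_i$. Hence
$$\|a\|^2+\sum_i\frac{u_i^2}{x_i}=\sum_iu_i(s_i-g_i)\le\frac{1+\varepsilon}{1-\varepsilon}\,\theta\le(1+3\varepsilon)\theta .$$
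Stability gives $\min\{1,a(e_i)/s_i\}\ge1-\varepsilon-u_i/(x_is_i)$. Finally, by the Cauchy–Schwarz inequality,
$$\sum_i\mu_i\frac{u_i}{x_is_i}\le\Big(\frac{\varepsilon^2}{\theta}\sum_i\frac{u_i^2}{x_i}\Big)^{1/2}\le2\varepsilon .\qquad∎$$

From now on, we assume that the initial potential exceeds $\theta$.

### 4.2 Rounding

Given a packing $S$, a *cluster* is a sequence $Q=(i_1,\dots,i_\ell)$ of items with pairwise disjoint vertex sets such that $f(e_{i_j}\mid S\cup\{i_1,\dots,i_{j-1}\})\ge w_{i_j}$ for all $j$.

We search for a cluster of size $\ell\le b$ in a set $H$ of items using the following *search tree*. Let $q=p^2b+mb$. A node is a pair $(Q,Z)$, where $Q$ is a cluster and $Z$ is a set of at most $q$ vertices and elements. The root is $(\varnothing,\varnothing)$. An item $i$ *fits* $(Q,Z)$ if $Q+i$ is a cluster and $V(i)\cup\{e_i\}$ is disjoint from $Z$.

- If no item of $H$ fits a node, the node is a *dead* leaf.
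- Otherwise, the node *chooses* one fitting item $i\in H$. It gets the child $(Q+i,\varnothing)$ and, if $|Z|<q$, the children $(Q,Z+z)$ for all $z\in V(i)\cup\{e_i\}$.

The search *succeeds*, and stops, if it reaches a node with $|Q|=\ell$. The size of the tree is bounded by a function of $p$, $b$ and $m$.

Let $\beta=(1+\varepsilon)^4/4$, and let $N[P]$ be the set of all items that meet some member of $P$.

> **Algorithm 2**
>
> Let $S=\varnothing$. While there are live items:
>
> 1. Stabilize $u$. Call item $i$ *stale* if $e_i\in X$ or $f(e_i\mid S)<w_i$. If there are stale live items, delete them and start the next iteration.
> 2. Let $M$ be the maximum of $f(e_i\mid S)$ over the support of $u$. Let $P$ consist of one maximizing item, and let $\sigma=\sqrt M/(1+\varepsilon)$.
> 3. With $\mathrm{out}_i$ defined by $U=N[P]$, let $H=\{i\in N[P]:u_i>0,\ (1+\varepsilon)s_i-\mathrm{out}_i>\beta\sigma\}$. Search $H$ for a cluster of size $\lambda|P|$. On success, replace $P$ by this cluster, multiply $\sigma$ by $1+\varepsilon$, and repeat this step.
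> 4. The search has failed. Record a *container*, which consists of all items of $N[P]$ (in $K$ or not) that have weight at most $M$ and fit no dead node. Then *commit* to $P$: add its elements to $S$ and delete the live items of $N[P]$.

The set $S$ is always a packing disjoint from $X$, so there are at most $r$ commitments. In Steps 2–4, every item in the support of $u$ has $w_i\le f(e_i\mid S)\le M$. In particular, the container includes the last set $H$.

**Lemma 4.3.** *Step 3 is executed at most $\lceil2/\varepsilon\rceil$ times in each iteration, so the sizes it searches for are at most $b$. It maintains $\sigma\cdot u(N[P])\le f(P\mid S)$ and $M\le f(P\mid S)\le|P|M$.*

*Proof.* Initially $P=\{i\}$, and $u(N[P])\le a(e_i)\le(1+\varepsilon)\sqrt M$ by (4). So the invariants hold at the start. The bound $f(P\mid S)\le|P|M$ always holds by submodularity.

Every $i\in H$ satisfies $(1+\varepsilon)\sqrt M\ge(1+\varepsilon)s_i>\beta\sigma$. Thus $w_i>M/16$, and $H$ is empty once $\sigma$ has grown by a factor of $4$. This bounds the number of executions. Moreover, by the AM–GM inequality, every $i\in H$ has
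$$\mathrm{out}_i<(1+\varepsilon)s_i-\beta\sigma\le\frac{(1+\varepsilon)^2w_i}{4\beta\sigma}=\frac{w_i}{(1+\varepsilon)^2\sigma}.$$
A cluster $Q\subseteq H$ of size $\lambda|P|$ has $f(Q\mid S)\ge w(Q)\ge4|P|M/\varepsilon$. Therefore
$$\sigma\,u(N[Q])\le\sigma\,u(N[P])+\sigma\sum_{i\in Q}\mathrm{out}_i\le\Big(\frac\varepsilon4+\frac1{(1+\varepsilon)^2}\Big)w(Q)\le\frac{f(Q\mid S)}{1+\varepsilon}.\qquad∎$$

When Algorithm 2 ends, we apply Lemma 2.1 to $S$. If $S$ or the resulting subset is good, we output it. Otherwise, all subsets of $S$ have value less than $12\theta$, and $\beta f(S)<(1-\varepsilon)\theta$. In this case we output $S$ and the cut $C$, defined as the union of all the containers with the set of all items that are stale with respect to the final $S$. The cut is specified by $X$, $S$ and the failed search trees, and hence by $O(r)$ integers.

**Lemma 4.4.** $\mu(C)\ge\gamma$.

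*Proof.* The potential starts above $\theta$, ends at $0$, and decreases only when items are deleted. In a commitment, the items of $N[P]\setminus H$ contribute at most $\beta\sigma\,u(N[P])\le\beta f(P\mid S)$ to (5). Every other deleted item is either in a container or stale. A stale item remains stale as $S$ grows, so all these items belong to $C$. Hence
$$\theta<\beta f(S)+2\mu(C)\theta/\varepsilon^2<(1-\varepsilon)\theta+2\mu(C)\theta/\varepsilon^2 .\qquad∎$$

### 4.3 The Cut Contains Little Optimal Weight

It remains to prove (3). The optimal items need not belong to $K$, so we replace them, one at a time, by items chosen in the search tree.

**Lemma 4.5.** *Consider a container recorded when the packing was $S'$. There are clusters $Q_1,\dots,Q_m\subseteq H$, each of size less than $b$, such that no element outside $O$ appears in two of them and, for every $j$, the set $S'\cup Q_j$ damages all but at most $b$ of the optimal items in the container.*

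*Proof.* We construct the clusters one after another. Let $F$ be the set of elements outside $O$ used by earlier clusters, so $|F|\le mb$. Let $Y$ initially be the set of optimal items in the container. These items are pairwise disjoint and meet $P$, so $|Y|\le pb$.

We walk down from the root, keeping the invariant that no item of $Y$ meets the current cluster $Q$. Suppose that we are at $(Q,\varnothing)$. If every $o\in Y$ has $f(o\mid S'\cup Q)<w_o$, we stop and take $Q$ as the new cluster. Otherwise, pick $o\in Y$ with $f(o\mid S'\cup Q)\ge w_o$, and let
$$Z^*=F\cup\bigcup_{o'\in Y-o}V(o').$$
Then $|Z^*|\le q$, and $o$ fits every node $(Q,Z)$ with $Z\subseteq Z^*$. Since $o$ is in the container, none of these nodes is dead.

As long as the item $i$ chosen at the current node $(Q,Z)$ has some $z\in(V(i)\cup\{e_i\})\cap Z^*$, we move to $(Q,Z+z)$. This child exists because $z\in Z^*\setminus Z$. Eventually the chosen item $i$ avoids $Z^*$. We then move to $(Q+i,\varnothing)$ and remove $o$ from $Y$. The invariant is preserved, and $e_i\notin F$.

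The search failed, so the walk stops after fewer than $b$ removals. At that point, all remaining items of $Y$ are damaged. ∎

*Proof of Lemma 4.1.* Only (3) is left to prove. By Lemma 4.3, the values $M$ of all the commitments add up to at most $f(S)<4\theta$. Let $T_j$ be the union, over all containers, of the elements of the cluster $Q_j$ from Lemma 4.5. By submodularity, $f(S\cup T_j)\le(1+b)f(S)$.

The sets $H$ of different containers involve different elements, because all items of an element belong to $N[P]$ together. Thus $T_1\setminus O,\dots,T_m\setminus O$ are pairwise disjoint. By Lemma 2.2, some $j$ satisfies
$$f(O\cup S)-f(O\cup S\cup T_j)\le f(O\cup S)/m\le2\,OPT/m .$$

Each optimal item of $C$ is of one of three kinds.

- Its element lies in $X$. These items weigh at most $f(O\cap X)$.
- It is one of the at most $b$ exceptions of some container. These items weigh at most $bf(S)$.
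- It is damaged by $S\cup T_j$. By Lemma 2.3, these items weigh at most $\big((1+b)f(S)+f(O)-f(O\cup S)+2\,OPT/m\big)/\varepsilon$.

Adding the three bounds gives (3). ∎

### 4.4 Proof of Proposition 1.2

We use multiplicative weights. Let $n'$ be the total number of items, $\eta=\gamma/4$ and $J=\max\{m,\lceil\eta^{-2}\ln n'\rceil\}$. In round $j=1,\dots,J$, we apply Lemma 4.1 with
$$\mu_i\propto\exp\Big(-\eta\sum_{j'<j}\varphi_{j'}(i)\Big).$$
If it returns a good packing, we stop. Otherwise, we set
$$\varphi_j(i)=\begin{cases}\min\{1,a_j(e_i)/s_i\}-(1-3\varepsilon)&\text{if it returns a price vector }a_j,\\ \mathbf 1[i\in C_j]-\gamma&\text{if it returns }S_j\text{ and a cut }C_j.\end{cases}$$
The rounds that return cuts are grouped into consecutive blocks of $m$. The set $X$ given to Lemma 4.1 is the union of the packings $S_j$ returned so far in the current block. Since $|\varphi_j|\le1$ and $J=O(\log n)$, we have $\mu_i\ge1/\mathrm{poly}(n)$, as required.

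Let $B$ be the set of items that belong to at least $\gamma J/2$ cuts. Let $\bar a$ be the average of the returned price vectors, or $0$ if there are none.

**Coverage.** In each round $\sum_i\mu_i\varphi_j(i)\ge0$, so the sum of the unnormalized weights grows by a factor of at most $1+\eta^2$. Hence, every $i\in K$ has
$$\frac1J\sum_j\varphi_j(i)\ge-\eta-\frac{\ln n'}{\eta J}\ge-\frac\gamma2 .$$
Let $\alpha$ be the fraction of rounds that return prices. For $i\in K\setminus B$, the last inequality gives
$$\alpha\,\frac{\bar a(e_i)}{s_i}>\alpha(1-3\varepsilon)+(1-\alpha)\gamma-\gamma\ge\alpha(1-4\varepsilon).$$
Thus $\alpha>0$ and $\bar a(e_i)\ge(1-4\varepsilon)s_i$. Obtain $a$ by rounding $\bar a$ down to multiples of $\frac\varepsilon p\sqrt{\varepsilon\tau/r}$. Then $(a,B)$ covers $K$. The norm bound implies that $a$ has $O(r)$ non-zero coordinates, so the description has the claimed size. The claimed space bound also holds, since we only keep the cuts, the weights and the running sum of the price vectors.

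**Banned optimal weight.** By subadditivity, $f(O\cap X)\le12m\theta$ in every round. The packings of a block are pairwise disjoint, so Lemma 2.2 gives
$$\sum_j\big(f(O)-f(O\cup S_j)\big)\le(J/m+1)\,OPT\le2J\cdot OPT/m .$$
Summing (3) over all cuts, we get
$$w(\bar O\cap B)\le\frac2\gamma\Big(12\big(m+b/\varepsilon\big)\theta+\frac{4\,OPT}{\varepsilon m}\Big).$$
The second term contributes at most $\zeta W/2$ by the choice of $m$. So does the first for large $p$, because $\theta\le W/p$ and $m,b,\gamma$ do not depend on $p$. ∎

## 5 Instances with a Dense Optimum

This section proves Proposition 1.3. We begin with unweighted graphs. Apart from its space bound, the next lemma follows from the $o(\Delta)$-approximation of Halldórsson and Radhakrishnan [HR94]. Our proof combines their clique removal with Shearer's occupancy argument [She95] and with the local stationarity idea of [LMRRW24].

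**Lemma 5.1.** *For all $\alpha\in(0,1]$ and $\omega>0$, and every large enough constant $\Delta$, there is a randomized algorithm running in polynomial time and linear space with the following guarantee. Given a graph with at most $\nu$ vertices, maximum degree at most $\Delta$ and an independent set of size at least $\alpha\nu$, it finds an independent set of size at least $\omega\nu/\Delta$ with probability at least $1/\Delta$.*

*Proof.* Let $h=\lceil2/\alpha\rceil$, and greedily remove disjoint $h$-cliques. Each clique contains at most one vertex of the independent set. Hence, the remaining graph is $K_h$-free and has $\nu'\ge\alpha\nu/2$ vertices.

Start from $I=\varnothing$. In each step, pick a uniformly random vertex $v$. Resample the part of $I$ in the closed neighborhood of $v$, uniformly among the options that keep $I$ independent. Output $I$ at a uniformly random one of the first $\Delta^2\nu$ time steps.

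Let $\psi_v(I)=\Delta\cdot\mathbf 1[v\in I]+|I\cap N(v)|$, which lies in $[0,\Delta]$. Fix an integer $\ell$ with $(\ell-1)\alpha/4\ge\omega+1$. We claim that $\mathbb E[\psi_v]\ge\ell$ right after resampling at $v$. Let $x$ be the number of neighbors of $v$ that have no neighbor in the fixed part of $I$. The options are $\{v\}$ and the independent subsets of these $x$ vertices.

- By Ramsey's theorem, there are at least $2^{\lfloor x^{1/h}\rfloor}$ options. At most $(x+1)^{2\ell}$ of them contain fewer than $2\ell$ neighbors of $v$. So the claim holds when $x\ge x_0$, for some $x_0=x_0(h,\ell)$.
- When $x<x_0$, the option $\{v\}$ has probability at least $2^{-x_0}$. So the claim holds provided that $\Delta\ge\ell2^{x_0}$.

Let $\mathcal D_t$ be the distribution of $I$ at time $t$, and let $\mathcal D_t^v$ be the result of resampling it at $v$. Resampling makes the distribution uniform within each class of options, so
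$$\mathrm{Ent}(\mathcal D^v_t)-\mathrm{Ent}(\mathcal D_t)=\mathrm{KL}(\mathcal D_t\,\|\,\mathcal D^v_t).$$
By concavity of entropy, $\mathrm{Ent}(\mathcal D_{t+1})$ is at least the average of $\mathrm{Ent}(\mathcal D^v_t)$ over $v$. The entropy never exceeds $\nu$, so the average of these divergences over $t$ and $v$ is at most $1/\Delta^2$. By Pinsker's inequality, the average total variation distance between $\mathcal D_t$ and $\mathcal D_t^v$ is at most $1/\Delta$.

It follows that the output satisfies $2\Delta\,\mathbb E|I|\ge\sum_v\mathbb E[\psi_v(I)]\ge(\ell-1)\nu'$, and hence $\mathbb E|I|\ge(\omega+1)\nu/\Delta$. Since $|I|\le\nu$, the lemma follows. ∎

Below, we repeat this algorithm $\Delta n$ times and keep the largest set, so that each call fails with probability at most $e^{-n}$. We make at most $p\log n$ calls up to a factor depending only on $\varepsilon$ and $\Lambda$. Since (A1) implies $n\ge p/8$, for large $p$ all calls succeed with probability at least $1-\varepsilon$. We assume that they do.

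**Lemma 5.2.** *Let $\omega\ge1$, and let $p$ be large enough in terms of $\varepsilon$, $\Lambda$ and $\omega$. Suppose that $w(E)\le\Lambda\tau$ and $w(\bar O\cap E)\ge\tau/(2\Lambda)$. Then we can find pairwise disjoint items of $E$ with total weight at least $\omega\theta$.*

*Proof.* Choose an integer $g$ for which $c_0=1/(8\Lambda g)$ satisfies $\omega(1+\varepsilon)^{-g}\le c_0$. Let $c_1=c_0/\Lambda$ and $\Delta=\lceil2p/c_1\rceil$. Split the allowed weights into $g$ groups according to their exponent modulo $g$. We try every group and keep the best result. In some group, the optimal items of $E$ weigh at least $4c_0\tau$.

We process the weight classes $E'\subseteq E$ of this group from heaviest to lightest, as follows.

1. Discard the items of $E'$ that meet a previously selected item.
2. Discard the items that meet more than $\Delta$ other items of $E'$.
3. Apply Lemma 5.1 to the intersection graph of the remaining items, with $\nu=|E'|$, density $c_1/2$ and gain $\omega'=2\omega/(c_0c_1)$. Select the items it returns.

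Assume for contradiction that the selected weight is less than $\omega\theta$. Each selected item meets at most $p$ optimal items, and items of later classes are lighter by a factor of at least $(1+\varepsilon)^g$. So Step 1 discards optimal weight at most $p\omega\theta(1+\varepsilon)^{-g}\le c_0\tau$ in total.

Call a class $E'$ *rich* if at least $c_1|E'|$ of its optimal items survive Step 1. The other classes hold surviving optimal weight at most $c_1\Lambda\tau=c_0\tau$. Hence, the rich classes weigh at least $2c_0\tau$ in total.

Every item meets at most $p$ optimal items, so Step 2 discards at most $p|E'|/\Delta\le c_1|E'|/2$ optimal items of $E'$. Thus, Lemma 5.1 applies to every rich class. The selected weight is therefore at least $2c_0\tau\omega'/\Delta\ge\omega\theta$, a contradiction. ∎

*Proof of Proposition 1.3.* Let $\omega=24\Lambda^2$. We repeatedly use Lemma 5.2 to find a set $I\subseteq E$ of pairwise disjoint items with $w(I)\ge\omega\theta$, stopping if none is found. We then apply Lemma 2.1 to the elements of $I$. If the result is good, we output it. Otherwise, we remove $I$ from $E$ and continue.

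In an unsuccessful iteration, $w(\bar O\cap I)\le f(\bar O\cap I)<12\theta$. Each iteration removes weight at least $\omega\theta$, so there are at most $\Lambda p/\omega$ iterations. The optimal weight removed over all of them is at most $12\Lambda\tau/\omega=\tau/(2\Lambda)$. Hence, the hypothesis of Lemma 5.2 always holds, and the process can end only by outputting a good packing. ∎
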